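\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dom}{dom}

\title{The Singer conjecture for Gromov--Thurston manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Singer conjecture for Gromov--Thurston manifolds, in every dimension and for every degree of branching. This removes the restriction on the degree in a theorem of Avramidi, Okun and Schreve. The proof twists the de Rham complex by a large representation of the ambient Lie group and establishes a spectral gap. In odd dimensions, the gap also yields exponential growth of torsion in twisted cohomology.
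\end{abstract}

\section{Introduction}

For $n\ge 3$, let $M_0$ be a closed, oriented hyperbolic $n$-manifold, and let $M\to M_0$ be a finite cover branched along a totally geodesic submanifold of codimension two. The hyperbolic metric pulls back to a metric on $M$ whose cone angles are multiples of $2\pi$. We call a manifold with this local geometry \emph{branched hyperbolic} (Definition \ref{def:br}). Among the cyclic branched covers of arithmetic manifolds (Example \ref{ex:GT}), Gromov and Thurston \cite{GT} found, for each $n\geq4$, manifolds that admit curvature arbitrarily close to $-1$ but no hyperbolic metric.

The Singer conjecture \cite[Conjecture 11.1]{Lue} predicts that the $L^2$-Betti numbers of a closed aspherical manifold vanish outside the middle degree. Our main result confirms this for the manifolds above.

\begin{THM}\label{A}
Let $M$ be a closed branched hyperbolic $n$-manifold with sofic fundamental group. Then
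\[ b_j^{(2)}(\widetilde M)=0\qquad\text{for all } j\neq n/2 .\]
In particular, every Gromov--Thurston manifold satisfies the Singer conjecture.
\end{THM}

The unbranched case is due to Dodziuk \cite{Dod}. Donnelly and Xavier \cite{DX} proved vanishing under a pinching condition, but for $n=2m+1$ their estimate misses the degrees $m$ and $m+1$. Anderson's examples \cite{And} show that pinching of the universal cover alone cannot give vanishing there. The strongest earlier result known to us is that of Avramidi, Okun and Schreve \cite{AOS}. They proved the conjecture for Gromov--Thurston covers whose degree avoids a finite set of primes, which depends on the base and the branch locus. Theorem \ref{A} has no condition on the degree, and it needs neither a cyclic cover nor a totally geodesic hypersurface.

We use twisted coefficients as in Wa{\ss}ermann's work \cite{Was} on the $L^2$-torsion of cusped hyperbolic manifolds, which builds on L\"uck and Schick \cite{LS}. There, the de Rham complex is twisted by a representation of $\SO_0(n,1)$ with its canonical metric. The manifold is split into a part modelled on $\HH^n$ and standard ends, and uniform estimates for the spectrum near $0$ are assembled from the two models. Our splitting is analogous, with tubes around the branch locus in place of cusps. Let $n=2m+1$, and let $V_p$ be the representation with highest weight $(p,\dots,p)$. Write $2\pi k(M)$ for the largest cone angle and $w(M)$ for the width of the tubes.

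\begin{THM}\label{B}
For $n$ odd, $k\ge1$ and $w>0$, there are constants $p_0=p_0(n,k,w)$ and $C=C(n,k,w)$ with the following property. Let $p\ge p_0$, let $M$ be a branched hyperbolic $n$-manifold with $k(M)\le k$ and $w(M)\ge w$, and let $\tau$ be a unitary representation of $\pi_1M$. Then every $V_p\otimes\tau$-valued form $\omega$ in the domain of $d+\delta$ satisfies
\[ \|\omega\|\le Cp\,\|(d+\delta)\omega\| .\]
\end{THM}

By a theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ}, twisting multiplies the $L^2$-Betti numbers of a sofic group by the dimension of the representation. So Theorem \ref{B} gives Theorem \ref{A} for odd $n$. For even $n$, we apply it to $M\times\RR$.

Away from the branch locus, the gap is classical \cite{MM,BW,BV}. The use of large weights to force a gap also appears in Bismut, Ma and Zhang \cite{BMZ}, under a non-degeneracy condition that fails at the branch locus. There the Bochner formula acquires boundary terms, as in the work of Hodgson and Kerckhoff \cite{HK}. The new step is an estimate in the tube that avoids these terms. A certain quadratic element in the enveloping algebra of the symmetry group of the tube acts on $V_p$ as a scalar. The homotopy from Wigner's lemma \cite[I.4]{BW} then gives a bound which is polynomial in $p$. An Agmon estimate \cite{Agm} shows that the interaction between tubes is exponentially small in $p$.

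With the gap in hand, the small-time and large-time analysis of \cite{LS,Was} applies to the twisted $L^2$-torsion $T_{(2)}$. Let $t_p$ be the $L^2$-torsion per unit volume of $\HH^n$ with coefficients in $V_p$. It satisfies $(-1)^mt_p>0$. Let $V_p^-$ have highest weight $(p,\dots,p,-p)$.

\begin{THM}\label{C}
Let $n=2m+1$, and fix $k$ and $p\ge p_0(n,k,1)$. Let $M$ be a closed branched hyperbolic $n$-manifold with $k(M)\le k$ and $w(M)\ge1$, and put $\Gamma=\pi_1M$.
\begin{enumerate}
\item As $w(M)\to\infty$, we have $\log T_{(2)}(M,V_p)/\Vol(M)\to t_p$, uniformly in $M$.
\item Let $L\neq0$ be a $\Gamma$-module, free of finite rank over $\ZZ$, such that $L\otimes\CC\cong (V_p\otimes\tau_+)\oplus(V_p^-\otimes\tau_-)$ with $\tau_\pm$ unitary. Let $(\Gamma_i)$ be a decreasing sequence of normal subgroups of finite index with trivial intersection. Then the groups $H^j(\Gamma_i,L)$ are finite, and
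\[ \lim_{i\to\infty}\sum_j(-1)^{j+1}\frac{\log|H^j(\Gamma_i,L)|}{[\Gamma:\Gamma_i]}=\log T_{(2)}(M,L\otimes\CC).\]
If $w(M)$ is large enough, this limit is non-zero and has sign $(-1)^m$.
\end{enumerate}
\end{THM}

Such $L$ and $(\Gamma_i)$ exist for all Gromov--Thurston manifolds of odd dimension. Part (2) thus carries the exponential torsion growth found by Bergeron and Venkatesh \cite{BV} for locally symmetric spaces over to these manifolds. We make no claim about their untwisted $L^2$-torsion.

Section \ref{s:pre} contains the representation theory and geometry that we need, and Section \ref{s:known} lists known results on $L^2$-invariants. In Section \ref{s:bundle} we introduce the twisted de Rham complex and derive Theorem \ref{A} from Theorem \ref{B}. The last two sections prove Theorems \ref{B} and \ref{C}.

\section{Preliminaries}\label{s:pre}

\subsection{Representations of the ambient Lie group}

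For $l\ge0$, put $G_l=\SO_0(2l+1,1)$ and $K_l=\SO(2l+1)$, with Cartan decomposition $\mathfrak k_l\oplus\pp_l$. Choose bases $(X_i)$ of $\pp_l$ and $(Z_a)$ of $\mathfrak k_l$ that are orthonormal for $\frac12\tr(XY)$ and $-\frac12\tr(XY)$, respectively. The Casimir element is $\Omega_l=\sum X_i^2-\sum Z_a^2$.

Let $(\rho,W)$ be an irreducible finite-dimensional complex representation of $G_l$, with highest weight $\lambda=(\lambda_1,\dots,\lambda_{l+1})$. Then
\begin{equation}\label{cas}
\rho(\Omega_l)=|\lambda+\kappa|^2-|\kappa|^2,\qquad \kappa=(l,\dots,1,0).
\end{equation}
We give $W$ an inner product for which $\mathfrak k_l$ acts by skew-adjoint and $\pp_l$ by self-adjoint operators \cite[Lemma 3.1]{MM}. This defines the canonical metric $|v|_{gK_l}=|\rho(g)^{-1}v|$ on the flat bundle $\HH^{2l+1}\times W$.

The following lemma is known (compare \cite[Chapter II]{BW} and \cite[Lemma 4.1]{BV}). We include the proof because the exact constant matters.

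\begin{lemma}\label{boch}
\begin{enumerate}
\item Let $(R,\mathcal U)$ be a unitary representation of $G_l$, and let $\xi\in\Lambda^*\pp_l^*\otimes W\otimes\mathcal U^\infty$ be $K_l$-invariant. Then
\[\big\langle(\rho(\Omega_l)-R(\Omega_l))\xi,\xi\big\rangle\ge\lambda_{l+1}^2\|\xi\|^2 .\]
\item On an oriented, possibly incomplete hyperbolic $(2l+1)$-manifold, let $\omega$ be a smooth, compactly supported form with values in the flat bundle of $W$, tensored with a flat unitary bundle. Then $\|(d+\delta)\omega\|\ge|\lambda_{l+1}|\,\|\omega\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon_i$ and $\iota_i$ be exterior and interior multiplication by $X_i$. In both situations $d+\delta=D+A$, where
\[ D=\sum(\varepsilon_i-\iota_i)R(X_i),\qquad A=\sum(\varepsilon_i+\iota_i)\rho(X_i).\]
In (2), the $R(X_i)$ are the horizontal derivatives on the frame bundle. The operators $D$ and $A$ are symmetric and anticommute, so $(d+\delta)^2=D^2+A^2$. By Kuga's lemma \cite[II.2.3]{BW}, $(d+\delta)^2=\rho(\Omega_l)-R(\Omega_l)$. It therefore suffices to show that $A^2\ge\lambda_{l+1}^2$.

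The operators $\varepsilon_i+\iota_i$ make $\Lambda^*\pp_l^*$ a sum of spin modules $S$. By Parthasarathy's formula \cite{Par}, $A^2$ acts on the $\mathfrak k_l$-type of $S\otimes W$ with highest weight $\nu$ as
\[|\lambda+\kappa|^2-\sum_{i\le l}\big(\nu_i+\kappa_i-\tfrac12\big)^2 .\]
By the branching rule, a $K_l$-type of $W$ has $i$-th entry at most $\lambda_i$. The weights of $S$ have entries $\pm\frac12$. Hence $0\le\nu_i\le\lambda_i+\frac12$ for $i\le l$, and the expression is at least $\lambda_{l+1}^2$.
\end{proof}

Now let $m\ge1$, and let $(\rho,V_p)$ be the representation of $G_m$ with highest weight $(p,\dots,p)$, where $p\geq1$ is an integer. Note that $\|\rho(Y)\|\le C_mp\,|Y|$ for $Y$ in the Lie algebra. The stabilizer of a subspace $\HH^{2m-1}\subset\HH^{2m+1}$ has identity component $G_{m-1}\times\SO(2)$. Let $Y_0$ generate the second factor, with period $2\pi$.

\begin{lemma}\label{branch}
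There is an orthogonal decomposition $V_p=\bigoplus_{j=-p}^pW_j$, where $W_j$ is the irreducible $G_{m-1}$-module with highest weight $(p,\dots,p,j)$. On $W_j$ we have
\[\rho(\Omega_{m-1})=c_p+j^2,\qquad \rho(Y_0)^2=-j^2,\]
with $c_p\ge0$ independent of $j$. In particular, $z:=\Omega_{m-1}+Y_0^2$ acts on $V_p$ as the scalar $c_p$.
\end{lemma}

\begin{proof}
By the branching rules, the restriction of $V_p$ to $\mathfrak{so}(2m+1,\CC)$ is irreducible with highest weight $(p,\dots,p)$. Its further restriction to $\mathfrak{so}(2m,\CC)$ is $\bigoplus W_j$. The summands are pairwise non-isomorphic, so they are orthogonal and $Y_0$ acts on each by a scalar. The value of the Casimir element follows from \eqref{cas}.

A highest weight vector of $W_j$ has a weight $(p,\dots,p,j,j')$ in $V_p$. The weight spaces of $V_p$ whose first $m-1$ entries equal $p$ form the irreducible $\mathfrak{so}(4,\CC)$-module with highest weight $(p,p)$. All weights of that module have two equal entries. Hence $j'=j$, and $\rho(Y_0)^2=-j^2$.
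\end{proof}

The sign of $Y_0^2$ in $z$ is opposite to its sign in $\Omega_m$.

\subsection{Branched hyperbolic manifolds}

For an integer $k\ge1$, let $\HH^n_k$ be the space $\HH^{n-2}\times\RR^2$ with the metric
\begin{equation}\label{model}
\cosh^2r\;g_{\HH^{n-2}}+dr^2+\sinh^2r\;d\theta^2,\qquad \theta\in\RR/2\pi k\ZZ,
\end{equation}
where $re^{i\theta/k}$ is the coordinate on $\RR^2$. We call $\{r=0\}$ the \emph{axis}. The metric is locally bi-Lipschitz to a smooth one. Reducing $\theta$ modulo $2\pi$ gives a $k$-fold branched cover $\HH^n_k\to\HH^n$.

\begin{dfn}\label{def:br}
A \emph{branched hyperbolic manifold} is a connected, oriented $n$-manifold $M$ with a complete metric that is locally isometric to the spaces $\HH^n_k$. Its \emph{branch locus} $\Sigma$ is the set of points corresponding to an axis with $k\ge2$, and $k(M)$ is the supremum of the $k$ that occur. The \emph{width} $w(M)$ is the supremum of all $w$ for which the $w$-neighborhoods of the components of $\Sigma$ are disjoint and each has the form $\Lambda\backslash\{r<w\}$. Here $\Lambda$ is a group of isometries of some $\HH^n_k$ that acts freely and properly on the axis.
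\end{dfn}

If $M$ is closed, then $k(M)<\infty$ and $w(M)>0$. All cone angles are at least $2\pi$, so $M$ is locally CAT$(-1)$. Thus $M$ is aspherical, and the components of $\Sigma$ are $\pi_1$-injective hyperbolic manifolds. The holonomy of $M\setminus\Sigma$ is trivial on meridians. We therefore have a holonomy homomorphism $\pi_1M\to\SO_0(n,1)$ and an equivariant developing map $\widetilde M\to\HH^n$.

\begin{example}\label{ex:GT}
Let $q$ be a quadratic form over a totally real field $F$, of signature $(n,1)$ at one place and definite at the others. Let $M_0$ be a closed quotient of $\HH^n$ by a torsion-free subgroup of finite index in $\SO(q,\mathcal O_F)\cap\SO_0(n,1)$. Suppose that a closed totally geodesic hypersurface $N$ divides $M_0$ into two parts $M^\pm$, and that a non-empty closed totally geodesic hypersurface of $N$ divides $N$ into two parts $N^\pm$. Glue $k$ copies of $M^+$ and $k$ copies of $M^-$ in a cycle, alternately along $N^+$ and $N^-$. The result $M$ is a \emph{Gromov--Thurston manifold} of degree $k$. The width can be made arbitrarily large \cite{GT}.

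The group $\pi_1M$ is residually finite, hence sofic; this goes back to Giralt \cite{Gir}. Indeed, $\pi_1M_0$ is virtually compact special \cite{BHW}, and so are the quasiconvex subgroups carried by the components of $M^\pm$. We obtain $M$ by attaching these pieces one at a time along locally convex subspaces of compact, locally CAT$(-1)$ spaces. By Wise's hierarchy theorem \cite{Wise}, $\pi_1M$ is virtually special.

For odd $n$, modules $L$ as in Theorem \ref{C} also exist. The tensor product of the representations $V_p\oplus V_p^-$ over all real places of $F$ has a Galois invariant isomorphism class. Some multiple of it is therefore a rational representation of $\mathrm{Res}_{F/\mathbb Q}\SO(q)$, and contains an invariant lattice. The factors at the definite places are unitary.
\end{example}

\subsection{Heat kernels}\label{s:heat}

Let $n=2m+1$. Consider a family of complete, smooth Riemannian $n$-manifolds with flat Hermitian bundles of a fixed rank. We say that it has \emph{bounded geometry} if the injectivity radii are bounded below, and if the curvature and the form $h^{-1}\nabla h$ of the bundle metric $h$ are bounded together with each of their covariant derivatives. Write $e^j_t(x)$ for the pointwise trace of the heat kernel on $j$-forms. We use two standard facts, which hold for $0<t\le T$ with constants depending only on $T$ and the bounds (see \cite[Chapter 2]{BGV} and \cite{CGT}).
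\begin{enumerate}
\item[(H1)] We have $e^j_t(x)=\sum_{i=0}^m a^j_i(x)\,t^{i-n/2}+O(t^{1/2})$, with bounded and locally determined coefficients $a_i^j$.
\item[(H2)] If the balls of radius $u\ge1$ around $x$ and $x'$ are isometric, together with their flat Hermitian bundles, then $|e^j_t(x)-e^j_t(x')|\le C_Te^{-u^2/(C_Tt)}$.
\end{enumerate}
The second is the principle of not feeling the boundary, as used in \cite[Theorem 2.26]{LS} and \cite{Was}. If the Laplacians have a spectral gap, we define the \emph{torsion density}
\begin{equation}\label{dens}
\mathfrak t(x)=\frac12\sum_j(-1)^jj\left(\int_0^1\Big(e^j_t-\sum_i a^j_it^{i-n/2}\Big)\frac{dt}t+\sum_i\frac{a^j_i}{i-n/2}+\int_1^\infty e^j_t\,\frac{dt}t\right).
\end{equation}
For a closed manifold $M$, the integral over $M$ of its own density is the logarithm of the analytic torsion $T(M)$. The integral over $M$ of the density of $\widetilde M$ is the logarithm of the analytic $L^2$-torsion $T_{(2)}(M)$.

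\section{Some known results on $L^2$-invariants}\label{s:known}

For a homomorphism $\rho\colon\Gamma\to\mathrm{GL}(V)$, let $\tilde\rho\colon\CC\Gamma\to\mathrm{End}(V)\otimes\CC\Gamma$ be the algebra homomorphism with $\gamma\mapsto\rho(\gamma)\otimes\gamma$. We write $\rk_\Gamma$ for the von Neumann rank.

\begin{theorem}[\cite{BJ}]\label{BJ}
Let $\Gamma$ be sofic and let $V$ be a finite-dimensional complex representation. Then $\rk_\Gamma\tilde\rho(a)=\dim V\cdot\rk_\Gamma a$ for every matrix $a$ over $\CC\Gamma$.
\end{theorem}

Consequently, for a free cocompact $\Gamma$-CW complex $X$,
\begin{equation}\label{twist}
\dim_{\mathcal N(\Gamma)}H^j(\Gamma\backslash X;V\otimes\ell^2\Gamma)=\dim V\cdot b_j^{(2)}(X;\Gamma).
\end{equation}
Here $\dim_{\mathcal N(\Gamma)}$ is the dimension function for arbitrary modules of \cite[Chapter 6]{Lue}.

\begin{theorem}[\cite{Dod}]\label{Dod}
A closed hyperbolic $d$-manifold has $b_j^{(2)}=0$ for $j\neq d/2$.
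\end{theorem}

\begin{theorem}[\cite{Mul}; see also {\cite[Section 2]{BV}}]\label{CM}
Let $M$ be a closed, oriented manifold of odd dimension, and let $L$ be a local system of free abelian groups of finite rank with finite cohomology. Then, for any choice of smooth metrics,
\[\log T(M,L\otimes\CC)=\sum_j(-1)^{j+1}\log|H^j(M;L)| .\]
\end{theorem}

In the situation of Theorem \ref{C}, $T_{(2)}$ agrees with the topological $L^2$-torsion by \cite{Zha}, so it does not depend on the smooth metrics chosen. Finally, the torsion density of $\HH^{2m+1}$ with coefficients in $V_p$ or $V_p^-$ is the constant $t_p$, and $(-1)^mt_p>0$ by \cite[Proposition 5.2]{BV}.

\section{The canonical bundle over a branched hyperbolic manifold}\label{s:bundle}

Let $M$ be a branched hyperbolic manifold of dimension $n=2m+1$ with fundamental group $\Gamma$, and let $(\tau,\mathcal H)$ be a unitary representation of $\Gamma$. The holonomy makes $V_p$ a representation of $\Gamma$, again denoted by $\rho$. We pull the canonical metric back to $\widetilde M\times V_p$ along the developing map. A \emph{$V_p\otimes\tau$-valued form on $M$} is a measurable $V_p\otimes\mathcal H$-valued form on $\widetilde M$ with $\gamma^*\omega=(\rho(\gamma)\otimes\tau(\gamma))\omega$ for all $\gamma\in\Gamma$. Norms are $L^2$-norms over $M$.

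Let $d$ be the distributional exterior derivative, with domain $\{\omega\in L^2: d\omega\in L^2\}$. Let $\delta$ be its Hilbert space adjoint, and put $Q=d+\delta$. This operator is self-adjoint, and $\|Q\omega\|^2=\|d\omega\|^2+\|\delta\omega\|^2$. We record four elementary facts.

\begin{enumerate}
\item[(F1)] Membership in $\dom d$ can be tested on $M\setminus\Sigma$. This holds because a submanifold of codimension two supports no non-zero distribution in $H^{-1}_{\rm loc}$.
\item[(F2)] A bounded real Lipschitz function $\phi$ preserves $\dom Q$, and we have $|Q(\phi\omega)-\phi Q\omega|=|\nabla\phi|\,|\omega|$. By completeness, the compactly supported elements of $\dom Q$ are dense in the graph norm. Where the metric is smooth, they can be approximated by smooth forms.
\item[(F3)] An estimate $\|\omega\|\le C\|Q\omega\|$ on $\dom Q$ holds if and only if every closed $L^2$-form $\omega$ has a primitive of norm at most $C\|\omega\|$. Hence it persists, with a controlled constant, under bi-Lipschitz changes of the two metrics.
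\item[(F4)] The forms with $\omega,d\omega\in L^2_{\rm loc}$ give a fine resolution of the local system $V_p\otimes\mathcal H$. Thus they compute $H^*(M;V_p\otimes\tau)$.
\end{enumerate}

By (F3) and (F4), Theorem \ref{B} says in particular that, for $p\geq p_0$, every closed $L^2$-form represents the zero class in $H^*(M;V_p\otimes\tau)$. We postpone the proof of Theorem \ref{B} to the next section and first derive Theorem \ref{A}. For even dimensions, we need one more step.

\begin{proposition}\label{even}
Let $M$ be a closed branched hyperbolic manifold of dimension $2m$. Regard $V_p$ as a representation of $\SO_0(2m,1)\subset G_m$. If $p$ is large, then for every unitary $\tau$ and every $j>m$, the restriction map
\[H^j(M;V_p\otimes\tau)\to H^j(\Sigma;V_p\otimes\tau)\]
is injective.
\end{proposition}

\begin{proof}
Give $M'=M\times\RR$ the metric $\cosh^2t\;g_M+dt^2$. Applied to $\HH^{2m}_k$, this construction yields $\HH^{2m+1}_k$, and the distances $r,r'$ to the axes satisfy $\sinh r'=\cosh t\,\sinh r$. So $M'$ is branched hyperbolic, with $k(M')=k(M)$ and $w(M')\ge w(M)$. Take $p$ so large that Theorem \ref{B} applies to $M'$.

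A class in the kernel of the restriction map is represented by a smooth closed $j$-form $\omega$ with compact support in $M\setminus\Sigma$. It suffices to represent the same class by a closed $L^2$-form on $M'$.

Let $X_0\in\pp_m$ be the unit normal to $\HH^{2m}$, and let $X_1,\dots,X_{2m}$ be tangent to it. The eigenspaces of $\rho(X_0)$ split the flat bundle over $M\setminus\Sigma$ into subbundles $E_\mu$, for integers $|\mu|\le p$. They are parallel for the canonical metric connection $\nabla$. Write $X_i=X_i^++X_i^-$ with $[X_0,X_i^\pm]=\pm X_i^\pm$. On $M\setminus\Sigma$ we then have
\[ d=d^\nabla+\partial_++\partial_-,\qquad \partial_\pm=\sum_{i=1}^{2m}\varepsilon_i\,\rho(X_i^\pm),\]
and $\partial_\pm$ changes $\mu$ by $\pm1$.

The operator $\partial_+$ is the differential computing $H^*(\mathfrak n,V_p)$, where $\mathfrak n$ is the abelian algebra spanned by the $X_i^+$. We apply Kostant's theorem \cite{Kos} with $\lambda+\kappa=(p+m,\dots,p+1,p)$. For $j>m$, it shows that $X_0$ acts on $H^j(\mathfrak n,V_p)$ by $-(p+j-m)-m=-p-j$. Since $X_0$ acts on $\Lambda^j\mathfrak n^*$ by $-j$, the complex $\partial_+$ is exact at $\Lambda^j\otimes E_\mu$ for all $\mu>-p$.

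Let $\omega_\mu$ be the non-zero component of $\omega$ with the largest $\mu$. Then $d\omega=0$ gives $\partial_+\omega_\mu=0$. If $\mu>-p$, we can write $\omega_\mu=\partial_+\eta$, where $\eta$ is smooth, takes values in $E_{\mu-1}$ and has compact support in $M\setminus\Sigma$. All components of $\omega-d\eta$ have index less than $\mu$. Repeating this, we find that $\omega$ is cohomologous to a form $\omega^-$ with values in $E_{-p}$. By symmetry, it is also cohomologous to a form $\omega^+$ with values in $E_p$. Moreover, $\omega^+-\omega^-=d\eta'$ for a smooth $\eta'$ with compact support in $M\setminus\Sigma$.

Pull these forms back to $M'$. Let $\beta(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. The closed form $\omega^-+d(\beta\eta')$ represents our class. It equals $\omega^-$ for $t\le0$ and $\omega^+$ for $t\ge1$. A vector in $E_\mu$, transported flatly to height $t$, has its length multiplied by $e^{-\mu t}$. So the squared norm of the form over each end is at most a constant times
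\[\int_0^\infty e^{-2pt}(\cosh t)^{2m-2j}\,dt<\infty .\]
By Theorem \ref{B}, the class is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\tau=\ell^2\Gamma$ and $p$ large. If $n$ is odd, Theorem \ref{B} gives $H^*(M;V_p\otimes\ell^2\Gamma)=0$, and \eqref{twist} shows that all $L^2$-Betti numbers vanish.

Let $n=2m$ and $j>m$. We apply \eqref{twist} to $\widetilde M$ and to the preimage of $\Sigma$ in $\widetilde M$. The components $S$ of $\Sigma$ are $\pi_1$-injective, so Proposition \ref{even} gives
\[ b_j^{(2)}(\widetilde M)\le\sum_S b_j^{(2)}(\widetilde S).\]
The right side vanishes by Theorem \ref{Dod}, since $\dim S=2m-2$. Poincar\'e duality takes care of $j<m$. Gromov--Thurston manifolds have sofic fundamental groups by Example \ref{ex:GT}.
\end{proof}

\begin{remark}
Soficity enters only through Theorem \ref{BJ}. For Gromov--Thurston manifolds of odd dimension, that theorem can be replaced by a short reduction modulo primes, in the spirit of its proof. Take $L$ as in Example \ref{ex:GT}. For a subgroup $\Gamma'$ of finite index, the groups $H^j(\Gamma',L)$ are finite by Theorem \ref{B}. By Hadamard's inequality, their orders are at most $e^{c[\Gamma:\Gamma']}$, with $c$ independent of $\Gamma'$. If $\Gamma'$ acts trivially on $L/\ell L$ for a prime $\ell$, then
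\[b_j(\Gamma')\le\dim_{\mathbb F_\ell}H^j(\Gamma',L/\ell L)\le 2c\,[\Gamma:\Gamma']/\log\ell .\]
L\"uck's approximation theorem \cite[Chapter 13]{Lue} now gives $b_j^{(2)}\le2c/\log\ell$ for every $\ell$.
\end{remark}

\section{The spectrum near $0$}

Throughout this section, $n=2m+1$.

\subsection{The estimate in a tube}

The group $H=G_{m-1}\times\RR/2\pi k\ZZ$ acts isometrically on $\HH^n_k$. It acts on $V_p$ through its image $G_{m-1}\times\SO(2)$ in $G_m$. Let $\Lambda\subset H$ act freely and properly on the axis, and let $(\tau,\mathcal H)$ be a unitary representation of $\Lambda$.

\begin{proposition}\label{tube}
There is a constant $C_0$, depending only on $n$, with the following property. If $\omega\in\dom Q$ is a $V_p\otimes\tau$-valued form on $\Lambda\backslash\HH^n_k$ with compact support in $\{r<1\}$, then
\[\|\omega\|\le C_0k^2p\,\|Q\omega\| .\]
\end{proposition}

\begin{proof}
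In this proof, $C$ denotes constants depending only on $n$. Let $H$ act on $V_p\otimes\mathcal H$-valued forms on $\HH^n_k$ by
\[U(h)\omega=\rho(h)\,(h^{-1})^*\omega .\]
This action is unitary and commutes with $d$, hence also with $\delta$. The forms on $\Lambda\backslash\HH^n_k$ are those with $U(\gamma^{-1})\omega=\tau(\gamma)\omega$ for $\gamma\in\Lambda$.

\medskip\noindent\emph{Step 1: the invariant part.}
The central element $\zeta=\exp(2\pi Y_0)$ generates the deck group of $\HH^n_k\to\HH^n$ and acts trivially on $V_p$. The $\zeta$-invariant forms and their orthogonal complement are both preserved by $Q$, so we may treat them separately. By (F1), pullback identifies the complex of invariant forms with the $L^2$-de Rham complex of the complete hyperbolic manifold $\Lambda\backslash\HH^n$, up to a constant factor in the norm. For these forms, Lemma \ref{boch}(2) and (F2) give $\|Q\omega\|\ge p\|\omega\|$. From now on, $\omega$ is orthogonal to the invariant forms.

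\medskip\noindent\emph{Step 2: smoothing along $H$.}
Use a partition of unity, pulled back from $\Lambda\backslash\HH^{n-2}$, to write $\omega$ as a finite sum of forms that lift to compactly supported forms $\omega_i$ on $\HH^n_k$. Replace $\omega_i$ by $\int_H\psi(h)U(h)\omega_i\,dh$, where $\psi\in C_c^\infty(H)$ runs through an approximate identity, and push the result down again. This approximates $\omega$ in the graph norm of $Q$. It preserves the support condition and the orthogonality to invariant forms. So we may assume that $\omega$ and $d\omega$ have derivatives of all orders along $H$ in $L^2_{\rm loc}$.

\medskip\noindent\emph{Step 3: a homotopy formula.}
Write the element of Lemma \ref{branch} as $z=\sum_\alpha\sigma_\alpha Y_\alpha^2$. Here $Y_\alpha$ runs through the $X_i\in\pp_{m-1}$ and $Y_0$, with $\sigma_\alpha=1$, and through the $Z_a\in\mathfrak k_{m-1}$, with $\sigma_\alpha=-1$. Each $Y$ in the Lie algebra of $H$ defines a vector field on $\HH^n_k$. By Cartan's formula,
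\[\rho(Y)-U(Y)=d\,\iota_Y+\iota_Yd .\]
The operators $\rho(Y)$ and $U(Y)$ commute with $d$ and with each other. Put
\[B=\sum_\alpha\sigma_\alpha\,\iota_{Y_\alpha}\big(\rho(Y_\alpha)+U(Y_\alpha)\big),\qquad P=c_p-U(z).\]
Since $\rho(z)=c_p$, we obtain
\[dB+Bd=\sum_\alpha\sigma_\alpha\big(\rho(Y_\alpha)^2-U(Y_\alpha)^2\big)=P .\]
The tensor $\sum\sigma_\alpha Y_\alpha\otimes Y_\alpha$ is $\mathrm{Ad}(H)$-invariant. So $B$ and $P$ commute with $U(H)$ and act on forms on $\Lambda\backslash\HH^n_k$. The formula also shows that $B\omega\in\dom d$. Therefore
\begin{equation}\label{hom}
\langle P\omega,\omega\rangle=\langle B\omega,\delta\omega\rangle+\langle Bd\omega,\omega\rangle .
\end{equation}

\medskip\noindent\emph{Step 4: positivity of $P$.}
Let $o\in\HH^{n-2}$ be the point fixed by $K_{m-1}$. Put $x_r=(o,r,0)$ and $F_r=\Lambda^*T^*_{x_r}\otimes V_p$, with the inner product at $x_r$. Let $(R,\mathcal U)$ be the unitary representation of $H$ induced from $\tau$, with $H$ acting by right translation. Define
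\[\xi_r(h)=\big(U(h^{-1})\omega\big)(x_r).\]
For almost every $r$, this is a smooth, $K_{m-1}$-invariant vector in $F_r\otimes\mathcal U$. With a suitable Haar measure,
\[\|\omega\|^2=\int_0^1\|\xi_r\|^2\cosh^{n-2}r\,\sinh r\;dr .\]
The vector fields $Z_a$ vanish at $x_r$. So in terms of $\xi_r$, our operators become
\begin{equation}\label{PB}
P=c_p-R(\Omega_{m-1})-R(Y_0)^2,\qquad
B=\sum_{Y}\iota_{Y(x_r)}\big(\rho(Y)-R(Y)\big),
\end{equation}
where the sum runs over the $X_i$ and $Y_0$.

Let $g_r\in G_m$ be the translation along the normal geodesic from $o$ to the image of $x_r$. It commutes with $K_{m-1}$, and $\rho(g_r)^{-1}$ is an isometry from $(V_p,|\cdot|_{x_r})$ to $V_p$. The group $K_{m-1}$ acts trivially on the two normal directions. Hence, as a unitary $K_{m-1}$-module, $F_r$ is a sum of four copies of $\bigoplus_j\Lambda^*\pp_{m-1}^*\otimes W_j$. On the component $\xi$ of $\xi_r$ in a summand with index $j$, Lemmas \ref{boch}(1) and \ref{branch} give
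\[\big\langle(c_p+j^2-R(\Omega_{m-1}))\xi,\xi\big\rangle\ge j^2\|\xi\|^2 .\]
The terms $j^2$ cancel. Summing over the components, we get
\begin{equation}\label{pos}
\big\langle(c_p-R(\Omega_{m-1}))\xi_r,\xi_r\big\rangle\ge0 .
\end{equation}
The eigenvalues of $R(Y_0)$ lie in $\frac{\sqrt{-1}}k\ZZ$. The eigenvalue $0$ does not occur in $\xi_r$, because $\omega$ is orthogonal to the $\zeta$-invariant forms. Thus
\begin{equation}\label{low}
\langle P\xi_r,\xi_r\rangle\ge\|R(Y_0)\xi_r\|^2\ge k^{-2}\|\xi_r\|^2 .
\end{equation}

\medskip\noindent\emph{Step 5: the size of $B$.}
Since $\xi_r$ is $K_{m-1}$-invariant, $\|R(Z_a)\xi_r\|\le Cp\|\xi_r\|$. Using $c_p\ge0$, we find
\begin{align*}
\sum_i\|R(X_i)\xi_r\|^2+\|R(Y_0)\xi_r\|^2
&=\langle(P-c_p)\xi_r,\xi_r\rangle+\sum_a\|R(Z_a)\xi_r\|^2\\
&\le\langle P\xi_r,\xi_r\rangle+Cp^2\|\xi_r\|^2 .
\end{align*}
For $r\le1$, the vectors $Y(x_r)$ in \eqref{PB} have length at most $\cosh1$. The norm of $\rho(Y)$ on $F_r$ equals $\|\rho(\mathrm{Ad}(g_r^{-1})Y)\|\le Cp$. The operators $R(Y)$ are skew-adjoint and commute with endomorphisms of $F_r$. So the formal adjoint of $B$ is $B^*=\sum_Y(\rho(Y)^*+R(Y))\,\iota_{Y(x_r)}^*$. Put $e=\langle P\omega,\omega\rangle^{1/2}$. Integrating over $r$ gives
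\[\|B\omega\|+\|B^*\omega\|\le C\,(e+p\|\omega\|).\]
By \eqref{low} we have $\|\omega\|\le ke$. Now \eqref{hom} yields
\[e^2\le C\,\|Q\omega\|\,(e+p\|\omega\|)\le2Ckp\;e\,\|Q\omega\| ,\]
and so $\|\omega\|\le ke\le2Ck^2p\,\|Q\omega\|$.
\end{proof}

\subsection{Proof of the spectral gap}

\begin{proof}[Proof of Theorem \ref{B}]
Put $r_0=\min(w,1)$ and $\eta=e^{-pr_0/8}$, and assume that $p$ is so large that $\eta\le\frac12$. Let $s$ be the distance from $\Sigma$, and write $\|\omega\|_{\rm out}$ for the $L^2$-norm over $\{s\ge r_0/2\}$. By (F2), we may assume that $\omega$ has compact support.

We first show that $\omega$ is concentrated near $\Sigma$ unless $Q\omega$ is large. Define
\[\phi=\begin{cases}0,& s\le r_0/4,\\ \eta\,\big(e^{p(s-r_0/4)/2}-1\big),& r_0/4\le s\le r_0/2,\\ 1-\eta,& s\ge r_0/2 .\end{cases}\]
Then $0\le\phi\le1$ and $|\nabla\phi|\le\frac p2(\phi+\eta)$. The form $\phi\omega$ is supported in the hyperbolic manifold $M\setminus\Sigma$. By Lemma \ref{boch}(2) and (F2),
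\[p\|\phi\omega\|\le\|Q(\phi\omega)\|\le\|Q\omega\|+\tfrac p2\|\phi\omega\|+\tfrac p2\eta\|\omega\| .\]
Since $\phi\ge\frac12$ on $\{s\ge r_0/2\}$, this gives
\begin{equation}\label{agmon}
\|\omega\|_{\rm out}\le\tfrac4p\|Q\omega\|+2\eta\|\omega\| .
\end{equation}

Next, let $\chi$ be the piecewise linear function of $s$ that equals $1$ for $s\le r_0/2$ and $0$ for $s\ge3r_0/4$. The form $\chi\omega$ is a sum of forms supported in disjoint tubes $\Lambda\backslash\{r<r_0\}$. Each group $\Lambda$ preserves the orientation, so it has a subgroup of index at most two that lies in the corresponding group $H$. After passing to this double cover where necessary, Proposition \ref{tube} applies to each summand. Hence
\[\|\chi\omega\|\le C_0k^2p\,\|Q(\chi\omega)\|\le C_0k^2p\,\big(\|Q\omega\|+4r_0^{-1}\|\omega\|_{\rm out}\big).\]
Combining this with $\|\omega\|\le\|\chi\omega\|+\|\omega\|_{\rm out}$ and \eqref{agmon}, we obtain
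\[\|\omega\|\le C_1p\,\|Q\omega\|+C_1p\,e^{-pr_0/8}\|\omega\| ,\]
with $C_1$ depending only on $n$, $k$ and $r_0$. Choose $p_0$ so that $C_1p\,e^{-pr_0/8}\le\frac12$ for all $p\ge p_0$. The theorem follows with $C=2C_1$.
\end{proof}

Conjugation by a reflection of $\HH^n$ interchanges $V_p$ and $V_p^-$. So Theorem \ref{B} also holds for $V_p^-$, with the same constants.

\section{Small-time and large-time convergence}

The following lemma is the convergence argument of \cite{LS,Was} in the presence of a gap; compare also \cite[Section 4]{BV}.

\begin{lemma}\label{conv}
Consider a family of bounded geometry, as in Section \ref{s:heat}, whose Laplacians are bounded below by a common constant $c>0$. Then the torsion density is bounded on the family. Moreover, for each $\epsilon>0$ there is $u$ such that $|\mathfrak t(x)-\mathfrak t(x')|\le\epsilon$ whenever the balls of radius $u$ around $x$ and $x'$ are isometric, together with their bundles.
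\end{lemma}

\begin{proof}
For $t\ge1$, the spectral theorem gives $e^j_t(x)\le e^{-c(t-1)}e^j_1(x)$. Together with (H1), this bounds \eqref{dens}. It also lets us fix $T$ so that the times $t\ge T$ contribute at most $\epsilon/4$ to each density. If the two balls are isometric, the coefficients $a^j_i$ at $x$ and $x'$ agree. By (H2), the times $t\le T$ then contribute at most a constant times
\[\int_0^Te^{-u^2/(C_Tt)}\,\frac{dt}t\]
to the difference. This tends to $0$ as $u\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We first smooth the metrics inside the tubes of radius $\frac12$, in a way that depends only on the cone angle $2\pi k'$. In \eqref{model}, replace $\sinh r$ by a fixed positive smooth function that equals $r/k'$ near $0$ and $\sinh r$ for $r\ge\frac12$. Replace the bundle metric at $(x,r,\theta)$ by its value at $(x,b(r),\theta)$, where $b$ is smooth, vanishes near $0$ and equals $r$ for $r\ge\frac12$. The new metrics are smooth, and bi-Lipschitz to the old ones with a constant depending only on $n$, $k$ and $p$. By Theorem \ref{B} and (F3), their Laplacians have a gap that is uniform over all $M$ under consideration, all covers of $M$ and all unitary twists.

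(1) The universal covers $\widetilde M$ are CAT$(-1)$ for the original metrics. So a ball in $\widetilde M$ that misses the branch locus is a hyperbolic ball, and each tube of radius $1$ is a copy of $\{r<1\}\subset\HH^n_{k'}$ with $k'\le k$. After smoothing, these covers and $\HH^n$ therefore form a family of bounded geometry. Given $\epsilon$, choose $u$ as in Lemma \ref{conv}. The density of $\widetilde M$ is uniformly bounded, and it is within $\epsilon$ of $t_p$ wherever $s>u+1$. Hence
\[\big|\log T_{(2)}(M,V_p)-t_p\Vol(M)\big|\le\epsilon\Vol(M)+C\Vol\{s\le u+1\}.\]
If $w(M)>u+1$, then \eqref{model} gives
\[\frac{\Vol\{s\le u+1\}}{\Vol(M)}\le\frac{\cosh^{n-1}(u+1)-1}{\cosh^{n-1}w(M)-1},\]
which tends to $0$ as $w(M)\to\infty$. This proves (1), and the same argument applies to $V_p^-$.

(2) Put $M_i=\Gamma_i\backslash\widetilde M$. By the gap, $H^*(M_i;L\otimes\CC)=0$. Since $M_i$ is aspherical, the groups $H^j(\Gamma_i,L)=H^j(M_i;L)$ are finite. The manifolds $M_i$ and $\widetilde M$, with the bundle of $L\otimes\CC$, satisfy the hypotheses of Lemma \ref{conv}, and the injectivity radius of $M_i$ tends to infinity. So the density of $M_i$ converges uniformly to that of $\widetilde M$, and
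\[\frac{\log T(M_i,L\otimes\CC)}{[\Gamma:\Gamma_i]}\longrightarrow\log T_{(2)}(M,L\otimes\CC).\]
The limit formula now follows from Theorem \ref{CM}. The flat unitary bundles of $\tau_\pm$ are trivial on $\widetilde M$, so
\[\log T_{(2)}(M,L\otimes\CC)=\dim\tau_+\cdot\log T_{(2)}(M,V_p)+\dim\tau_-\cdot\log T_{(2)}(M,V_p^-).\]
By (1), both logarithms on the right are non-zero and have sign $(-1)^m$ once $w(M)$ is large.
\end{proof}

\end{document}
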